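\documentclass{amsart}

\usepackage{amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\R}{{\mathbb R}}
\newcommand{\N}{{\mathbb N}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cQ}{{\mathcal Q}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\br}[1]{\langle #1\rangle}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}

\title[$L$-harmonic with no error]{For almost every stable operator $L$,\\
all smooth functions are locally $L$-harmonic,\\ with no error}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We characterize the symmetric stable operators~$L$ for which every
function in~$C^\infty(\overline{B_1})$ extends to an exact solution
of~$Lu=0$ in~$B_1$. This happens if and only if the symbol of~$L$ is
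uniformly nowhere smooth, and it happens for almost every kernel of
class~$C^\ell$. The extension is linear and loses a fixed number
of derivatives.

The same condition is equivalent to Runge approximation at polynomial
cost, and to H\"older stability in the nonlocal Calder\'on problem with
one measurement. With all measurements, we obtain H\"older stability
also for the sum of the one-dimensional fractional Laplacians in
dimension~$n\ge3$.
\end{abstract}

\maketitle

\section{Introduction}

One expects the solutions of an elliptic equation to be very special
functions. Dipierro, Savin and Valdinoci~\cite{DSV} discovered that, for
the fractional Laplacian, they are nevertheless dense: any smooth
function in a ball can be approximated by $s$-harmonic ones.
The error cannot be removed, because $s$-harmonic functions are analytic,
and reducing it may require exponentially large exterior data~\cite{RS2}.

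Here we determine the stable operators for which the error
\emph{can} be removed. It turns out that almost all of them have this
property. For these operators, the equation~$Lu=0$ in~$B_1$ puts no
constraint at all on the values of a smooth function in~$B_1$.

The idea is that a Fourier multiplier acts almost like a differential
operator at those frequencies where its symbol is close to a
polynomial. The symbol~$|\xi|^{2s}$ is singular only at the origin, so
fast oscillations are hard to produce from a distance. If the symbol
is singular everywhere, each plane wave can be produced from a distance
at a polynomial cost, and then whole Fourier series can be summed.

Throughout the paper, $n\ge2$ and~$s\in(0,1)$. A \emph{stable operator}
is an operator
$$ Lu(x):=\int_{S^{n-1}}\int_0^\infty
\frac{2u(x)-u(x+t\theta)-u(x-t\theta)}{t^{1+2s}}\,dt\,d\mu(\theta),$$
where~$\mu$ is a finite, even, nonnegative measure which is not
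concentrated on a hyperplane, see~\cite{RO,ROS}. Its symbol is
\begin{equation}\label{symbol}
m(\xi):=2\int_{S^{n-1}}\int_0^\infty
\frac{1-\cos(t\xi\cdot\theta)}{t^{1+2s}}\,dt\,d\mu(\theta)
=c_s\int_{S^{n-1}}|\xi\cdot\theta|^{2s}\,d\mu(\theta).
\end{equation}
The uniform measure gives the fractional Laplacian. A bounded
function~$u$ is \emph{$L$-harmonic} in~$B_1$ if~$\int u\,L\varphi=0$ for
all~$\varphi\in C_c^\infty(B_1)$.

Let~$\cP_d$ be the space of polynomials of degree at most~$d$,
with~$\cP_d:=\{0\}$ if~$d<0$. For a continuous function~$\sigma$, we set
$$ E_d(\sigma;\xi,r):=\inf_{P\in\cP_d}\ \sup_{B_r(\xi)}|\sigma-P|.$$
We say that~$L$ is \emph{rough on} a set~$\Gamma\subseteq S^{n-1}$ if
there are~$N\in\N$ and constants~$c_d>0$ such that
\begin{equation}\label{rough}
E_d(m;\omega,r)\ge c_d\,r^N\quad\mbox{for all $d\in\N$,
$\omega\in\Gamma$ and $r\in(0,1/2]$.}
\end{equation}
If~$\Gamma=S^{n-1}$, we simply say that~$L$ is \emph{rough}. Since~$N$ is
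arbitrary, the kernel of a rough operator may have any finite number of
continuous derivatives.

\begin{theorem}\label{MAIN}
For a stable operator~$L$, the following are equivalent.
\begin{itemize}
\item[(a)] $L$ is rough.
\item[(b)] There are~$p\in\N$ and a linear map which assigns to
any~$f,h\in C^\infty(\overline{B_1})$ a Schwartz function~$u$ such that
$$ u=f\quad\mbox{and}\quad Lu=h\quad\mbox{in }B_1,$$
and, for every~$j\in\N$,
$$ \|u\|_{C^j(\R^n)}\le C_j\big(\|f\|_{C^{j+p}(B_1)}+
\|h\|_{C^{j+p}(B_1)}\big).$$
\item[(c)] Every~$f\in C^\infty(\overline{B_1})$ has a bounded extension
to~$\R^n$ which is $L$-harmonic in~$B_1$.
\item[(d)] For every~$f\in C^\infty(\overline{B_1})$ there is~$C_f$ such
that, for all~$\epsilon\in(0,1)$, some function~$u$ which is $L$-harmonic
in~$B_1$ satisfies
$$ \|u-f\|_{L^\infty(B_1)}\le\epsilon\quad\mbox{and}\quad
\|u\|_{L^\infty(\R^n)}\le C_f\,\epsilon^{-C_f}.$$
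\end{itemize}
\end{theorem}

These properties are typical. Let~$C^\ell_{\rm e}$ be the Banach
space of even functions of class~$C^\ell$ on the sphere. Following~\cite{HSY},
a Borel property holds for \emph{almost every}~$k\in C^\ell_{\rm e}$ if
there is a compactly supported probability measure on~$C^\ell_{\rm e}$ for
which all translates of the exceptional set are null.

\begin{theorem}\label{AE}
Fix~$\ell\in\N$, and consider the stable operators
with~$d\mu=k\,d\theta$, where~$k\in C^\ell_{\rm e}$ is positive.
\begin{itemize}
\item[(i)] For almost every~$k$, properties (a)--(d) hold.
\item[(ii)] For a dense set of~$k$, given explicitly by~\eqref{explicit}
below, (b) holds with~$u\in C_c^\infty(B_R)$, where~$R$ depends only
on~$L$.
\end{itemize}
\end{theorem}

It was asked in~\cite{DSV} whether the approximating solutions can be
supported in a fixed ball, whether their norms can be controlled, and
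whether they can be found constructively. For the fractional Laplacian,
the support can be prescribed~\cite{GSU}, the cost is
exponential~\cite{RS1,RS2}, and an explicit approach was given
in~\cite{Kr}. Density theorems for other nonlocal operators, including
anisotropic stable ones, are in~\cite{DSV2,RS3,CGR}. All these results
concern approximation. For the operators in Theorem~\ref{AE}(ii), which
come arbitrarily close to the fractional Laplacian, we obtain zero error,
a fixed support and linear bounds at once. The extension is given by
a convergent series.

Theorem~\ref{MAIN} has some immediate consequences for a rough~$L$. Every
closed subset of~$\overline{B_1}$ is the zero set in~$\overline{B_1}$ of a
smooth $L$-harmonic function. In particular, unique continuation fails
for almost every kernel (other L\'evy operators without unique
continuation appear in~\cite{BS}). Also, applying~(b) at each time
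with~$h=-\partial_tf$, we see that every smooth function
on~$[0,T]\times\overline{B_1}$ extends to an exact solution
of~$\partial_tu+Lu=0$ in~$[0,T]\times B_1$.
\medskip

The main application of the density of $s$-harmonic functions has been the
fractional Calder\'on problem~\cite{GSU}, in which even a single
measurement determines the potential~\cite{GRSU}. The stability there is
logarithmic~\cite{RS1,Ru}, and this cannot be improved~\cite{RS2,BCR},
unless the unknown is further restricted, for instance to a
finite-dimensional space~\cite{RSi}. We show that this severe
ill-posedness disappears for typical stable operators.

Let~$W:=\R^n\setminus\overline{B_2}$, and let~$\widetilde H^s(U)$ denote the
closure of~$C_c^\infty(U)$ in~$H^s(\R^n)$. Given a bounded
potential~$q\ge0$ in~$B_1$ and~$g\in\widetilde H^s(W)$, let~$u$
solve~$(L+q)u=0$ in~$B_1$, with~$u-g\in\widetilde H^s(B_1)$. The exterior
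Dirichlet-to-Neumann map is
$$ \Lambda_q:\widetilde H^s(W)\to H^{-s}(W),\qquad
\Lambda_qg:=Lu\big|_W.$$
We fix a nonnegative~$g_0\in C_c^\infty(W)$ which is positive
on~$\partial B_4$, and we set
$$ \cQ_A:=\big\{q\ :\ 0\le q\le A,\ \|q\|_{H^s(B_1)}\le A\big\}.$$

\begin{theorem}\label{INV}
A stable operator is rough if and only if for every~$A>0$ there
are~$C,\alpha>0$ such that
\begin{equation}\label{single}
\|q_1-q_2\|_{L^2(B_1)}\le
C\,\|(\Lambda_{q_1}-\Lambda_{q_2})g_0\|_{H^{-s}(W)}^\alpha
\quad\mbox{for all }q_1,q_2\in\cQ_A.
\end{equation}
In this case there is also~$p\in\N$ such that the Lipschitz estimate
\begin{equation}\label{lip}
\|\vartheta\,(q_1-q_2)\|_{H^{-p}(\R^n)}\le
C_{A,\vartheta}\,\|\Lambda_{q_1}-\Lambda_{q_2}\|
\end{equation}
holds for all~$\vartheta\in C_c^\infty(B_1)$ and all
nonnegative~$q_i\in C^\infty(\overline{B_1})$
with~$\|q_i\|_{C^p(B_1)}\le A$.
\end{theorem}

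When the whole of~$\Lambda_q$ is known, far fewer singularities are needed.

\begin{theorem}\label{CYL}
Let~$n\ge3$, and let~$L$ be rough on~$S^{n-1}\cap(\Pi_1\cup\Pi_2)$,
where~$\Pi_1\ne\Pi_2$ are hyperplanes through the origin. Then for
every~$A>0$ there are~$C,\alpha>0$ such that
$$ \|q_1-q_2\|_{L^2(B_1)}\le C\,\|\Lambda_{q_1}-\Lambda_{q_2}\|^\alpha
\quad\mbox{for all }q_1,q_2\in\cQ_A.$$
This applies to~$L=(-\partial_1^2)^s+\dots+(-\partial_n^2)^s$.
\end{theorem}

The scope of these results has some limits. Operators with~$C^\infty$
kernels, such as the fractional Laplacian, are not rough. For them,
Theorems~\ref{MAIN} and~\ref{INV} say that (b)--(d) and~\eqref{single} fail.
Our measurement set~$W$ is unbounded, although for the operators in
Theorem~\ref{AE}(ii) the proofs of~\eqref{single} and~\eqref{lip} use only
a bounded annulus. We do not know whether the extension can be taken with
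compact support for almost every kernel.
\medskip

Several classical ideas enter the paper. Condition~\eqref{rough} plays a
role similar to Ehrenpreis' slow decrease condition for the surjectivity of
convolution operators~\cite{Eh}; we work modulo polynomials because the
data must vanish where the equation is solved. Its necessity is
proved with wave packets and uniform boundedness, in the spirit
of~\cite{Ho}. The link between smoothing and instability is developed
in~\cite{KRS}. Theorem~\ref{AE} is modeled on the prevalence of nowhere
differentiable functions~\cite{Hu} and on Weierstrass' example. The proof
of~\eqref{single} follows the scheme of~\cite{GRSU}, and the choice of
frequencies in Theorem~\ref{CYL} imitates~\cite{SU}.
\medskip

The construction of the exact extension has three steps:
\begin{itemize}
\item Near a frequency~$\eta$, roughness provides a measure which
annihilates polynomials but not the symbol. Its Fourier transform is
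very small in~$B_1$, while its image under~$L$ is close
to~$e^{i\eta\cdot x}$ there.
\item After cutting off, this gives an exterior datum of polynomial size
which produces~$e^{i\eta\cdot x}$, with an error concentrated near the same
frequency.
\item Thanks to this concentration, the errors form a contraction on
Fourier series, and a Neumann series removes them.
\end{itemize}

Section~\ref{PRE} gathers some facts on symbols and on the Dirichlet
problem. The three steps above, and their converse, are carried out in
Section~\ref{PW}. Rough kernels are constructed in Section~\ref{KER}, and
Section~\ref{CAL} deals with the inverse problem.

\section{Preliminary facts}\label{PRE}

We write~$\br\xi:=1+|\xi|$ and~$e_\eta(x):=e^{i\eta\cdot x}$. The Fourier
transform is normalized by~$\phi=\int\hat\phi(\xi)e_\xi\,d\xi$,
and~$\sigma(D)\phi:=\int\sigma(\xi)\hat\phi(\xi)e_\xi\,d\xi$. Thus
$$L(e_\eta a)=e_\eta\,m(\eta+D)a.$$
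Constants may depend on~$n$, $s$ and~$L$. The definition of~$L$
gives~$\|Lu\|_{C^j}\le C\|u\|_{C^{j+2}}$. By~\eqref{symbol}, the symbol is
comparable to~$|\xi|^{2s}$, it is not a polynomial near the origin, and
\begin{gather}
\label{holder}
|m(\xi)-m(\xi')|\le C\,|\xi-\xi'|^s\,(|\xi|+|\xi'|)^s,\\
\label{scaling}
E_d(m;\lambda\xi,\lambda r)=\lambda^{2s}E_d(m;\xi,r)\quad
\mbox{for }\lambda>0.
\end{gather}

We will design kernels through their symbols. In the next lemma,
\eqref{symbol} is used for signed measures.

\begin{lemma}\label{KS}
Let~$J:=\ell+n+2$. There is a bounded linear map~$w\mapsto k_w$
from~$C^J_{\rm e}$ to~$C^\ell_{\rm e}$ such that the symbol
of~$k_w\,d\theta$ is~$|\xi|^{2s}w(\xi/|\xi|)$.
\end{lemma}

\begin{proof}
Fix~$\phi\in C_c^\infty((1,2))$ with~$\int\phi(t)\,t^{-1-2s}\,dt=1$.
Let~$\kappa$ be the even function such that
$$ \int_{\R^n}\kappa(y)\cos(\xi\cdot y)\,dy=\phi(|\xi|)\,w(\xi/|\xi|).$$
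Then~$\int\kappa=0$ and~$|D^j\kappa(y)|\le C_j\|w\|_{C^J}\br y^{-J}$ for
all~$j$. Hence
$$ k_w(\theta):=-\frac12\int_0^\infty\kappa(\rho\theta)\,
\rho^{n-1+2s}\,d\rho$$
satisfies~$\|k_w\|_{C^\ell}\le C\|w\|_{C^J}$. Replacing~$t$ by~$\rho t$
in~\eqref{symbol}, we find that its symbol is
$$ -\int_0^\infty\!\!\int_{\R^n}\frac{1-\cos(t\xi\cdot y)}{t^{1+2s}}\,
\kappa(y)\,dy\,dt=w\Big(\frac\xi{|\xi|}\Big)\int_0^\infty
\frac{\phi(t|\xi|)}{t^{1+2s}}\,dt=|\xi|^{2s}\,w\Big(\frac\xi{|\xi|}\Big).
\qedhere$$
\end{proof}

Next we recall the standard theory of the Dirichlet problem,
see~\cite{RO,ROS}. The form~$\int u\,Lv$ is symmetric and coercive
on~$\widetilde H^s(B_1)$. For bounded~$q\ge0$,
let~$G_qF\in\widetilde H^s(B_1)$ be the weak solution of~$(L+q)u=F$
in~$B_1$. The operator~$G_q$ is symmetric and preserves nonnegativity.
The function~$L(1-|x|^2)_+^s$ is a positive constant in~$B_1$, as one sees
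from the one-dimensional identity along each line. The energy estimate
and the comparison principle therefore give
\begin{equation}\label{green}
\|G_qF\|_{H^s(\R^n)}\le C\|F\|_{L^2(B_1)},\qquad
|G_qF(x)|\le C\|F\|_{L^\infty(B_1)}(1-|x|)_+^s.
\end{equation}

The solution with exterior datum~$g$ is~$u=g-G_q(Lg)$. Every ray starting
in~$B_1$ crosses a fixed shell on which~$g_0$ is bounded below,
so~$-Lg_0\ge c>0$ in~$B_1$. Using the same barrier from below, we see that
for~$q\in\cQ_A$ the solution with datum~$g_0$ satisfies
\begin{equation}\label{positive}
c_A(1-|x|)^s\le u\le C\ \mbox{ in }B_1,\qquad\|u\|_{H^s(\R^n)}\le C.
\end{equation}
Finally, if~$u_i$ is the solution with potential~$q_i$ and datum~$g_i$, the
symmetry of the form gives Alessandrini's identity (see~\cite{GSU})
\begin{equation}\label{aless}
\big\langle(\Lambda_{q_1}-\Lambda_{q_2})g_1,\,g_2\big\rangle=
\int_{B_1}(q_1-q_2)\,u_1u_2\,dx.
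\end{equation}
It extends bilinearly to complex data.

\section{Generating the plane waves and proof of
Theorem~\ref{MAIN}}\label{PW}

The following lemma is the heart of the paper. It shows that a multiplier
which is not too close to a polynomial near the origin nearly reproduces
the constant~$1$ from a distance.

\begin{lemma}\label{KEY}
Let~$K\in\N$, $b>0$, $H\ge1$ and~$r\in(0,1]$. Let~$\sigma:\R^n\to\R$ satisfy
\begin{gather}
\label{H1}
|\sigma(0)|\le H,\qquad|\sigma(\zeta)-\sigma(\zeta')|\le
H\,|\zeta-\zeta'|^s\,(1+|\zeta|+|\zeta'|)^b,\\
\label{H2}
E_K(\sigma;0,r)\ge r^{K/2}.
\end{gather}
Set~$R:=r^{-(K+1)/(2s)}$. Then there is a smooth function~$a$, supported
in~$\{3\le|x|\le6R\}$, such that for all~$j\in\N$
$$ \|a\|_{C^j(\R^n)}\le C_j\,r^{-K/2}\qquad\mbox{and}\qquad
\|\sigma(D)a-1\|_{C^j(B_3)}\le C_j\,H\,r^{1/2}.$$
Here~$C_j$ depends only on~$j$, $n$, $s$ and~$b$.
\end{lemma}

\begin{proof}
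Write~$E_d:=E_d(\sigma;0,r)$, and choose~$d\in\{-1,0,\dots,K\}$ which
maximizes~$r^{-d/2}E_d$. By~\eqref{H2}, and since~$E_i=E_{-1}$ for~$i<0$,
\begin{equation}\label{choice}
E_d\ge r^{d/2}\qquad\mbox{and}\qquad E_{d-j}\le r^{-j/2}E_d\quad
\mbox{for all }j\ge0.
\end{equation}
The Hahn--Banach Theorem in~$C(\overline{B_r})$ gives a signed
measure~$\nu$ on~$\overline{B_r}$ which annihilates~$\cP_d$ and satisfies
$$ \int\sigma\,d\nu=1,\qquad\|\nu\|=\frac1{E_d}\le r^{-d/2}\le r^{-K/2}.$$
Consider the entire functions
$$ U(x):=\int e^{ix\cdot\zeta}\,d\nu(\zeta),\qquad
V(x):=\int\sigma(\zeta)\,e^{ix\cdot\zeta}\,d\nu(\zeta).$$
The derivatives of~$U$ at the origin of order~$j\le d$ vanish. Those of
order~$j\ge d+1$ are bounded by~$r^{j-d/2}\le r^{1/2}$. As for~$V$, we
have~$V(0)=1$. If~$\zeta^\alpha$ is a monomial of degree~$j\ge1$ and~$P$ is a
best approximation of~$\sigma$ in~$\cP_{d-j}$, then~\eqref{choice} gives
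$$ \left|\int\sigma\,\zeta^\alpha\,d\nu\right|=
\left|\int(\sigma-P)\,\zeta^\alpha\,d\nu\right|\le
\frac{r^jE_{d-j}}{E_d}\le r^{j/2}\le r^{1/2}.$$
Summing the Taylor series, we obtain
\begin{equation}\label{UV}
\|U\|_{C^j(B_6)}+\|V-1\|_{C^j(B_6)}\le C_j\,r^{1/2}.
\end{equation}

Now fix~$\chi\in C_c^\infty(B_6)$ with~$\chi=1$ in~$B_3$, and define
$$ a(x):=\big(\chi(x/R)-\chi(x)\big)\,U(x).$$
This function has the required support. It also has the required size,
since all derivatives of~$U$ are bounded by~$\|\nu\|$ in~$\R^n$.

By~\eqref{H1} we have~$|\sigma(\zeta)|\le2H\br\zeta^{b+1}$, and
so~\eqref{UV} gives~$\|\sigma(D)(\chi U)\|_{C^j}\le C_jHr^{1/2}$.
For the other term,
$$ \sigma(D)\big(\chi(\cdot/R)\,U\big)(x)=\iint\sigma(\zeta+\xi/R)\,
e^{ix\cdot(\zeta+\xi/R)}\,\hat\chi(\xi)\,d\xi\,d\nu(\zeta).$$
If we replace~$\sigma(\zeta+\xi/R)$ by~$\sigma(\zeta)$, the integral
becomes~$\chi(x/R)V(x)$, which is~$V(x)$ in~$B_3$. By~\eqref{H1} and the
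decay of~$\hat\chi$, the~$C^j$ norm of the difference is at
most~$C_jHR^{-s}\|\nu\|\le C_jHr^{1/2}$. Together with~\eqref{UV}, this
proves the last claim.
\end{proof}

\begin{corollary}\label{WAVE}
Let~$L$ be rough on~$\Gamma$. Then there is~$p$ with the following property.
Let~$\epsilon\in(0,1)$, and let either~$\eta=0$, or~$|\eta|\ge1$
and~$\eta/|\eta|\in\Gamma$. Then there is a smooth function~$a$, supported
in~$\{3\le|x|\le C(\br\eta/\epsilon)^p\}$, such that for all~$j\in\N$
$$ \|a\|_{C^j(\R^n)}\le C_j(\br\eta/\epsilon)^p\qquad\mbox{and}\qquad
\|m(\eta+D)a-1\|_{C^j(B_3)}\le C_j\,\epsilon.$$
The constants do not depend on~$\eta$ or~$\epsilon$.
\end{corollary}

\begin{proof}
We may assume that~$N\ge2$ in~\eqref{rough}. We apply Lemma~\ref{KEY} with
$$ \sigma:=m(\eta+\cdot),\qquad K:=4N+2,\qquad
r:=c\,\epsilon^2\br\eta^{-4},$$
where~$c>0$ is small. By~\eqref{holder}, condition~\eqref{H1} holds
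with~$b=1$ and~$H=C\br\eta^2$, so~$Hr^{1/2}\le C\epsilon$.
If~$|\eta|\ge1$, then~\eqref{scaling} and~\eqref{rough} give
$$ E_K(\sigma;0,r)\ge c_K\,(r/|\eta|)^N\ge c_K\,r^{2N}\ge r^{K/2}.$$
If~$\eta=0$, then~$E_K(\sigma;0,r)=r^{2s}E_K(m;0,1)$, and the last factor
is positive. So~\eqref{H2} holds in both cases.
\end{proof}

Since all derivatives of the error are bounded uniformly in~$\eta$, we can
now eliminate it.

\begin{lemma}\label{SUM}
There is~$\epsilon_n>0$ such that the following holds. For
each~$\eta\in\Z^n$, let~$a_\eta$ be a smooth function supported
in~$\{3\le|x|\le C\br\eta^p\}$, and set~$\rho_\eta:=m(\eta+D)a_\eta-1$.
Suppose that, for all~$j$ and~$\eta$,
$$ \|a_\eta\|_{C^j(\R^n)}\le C_j\br\eta^p,\qquad
\|\rho_\eta\|_{C^j(B_3)}\le C_j,\qquad
\|\rho_\eta\|_{C^{n+1}(B_3)}\le\epsilon_n.$$
Then there are~$p_0\in\N$ and a linear
map~$\cG:C^\infty(\overline{B_1})\to\cS(\R^n)$ such that
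\begin{gather}
\label{G1}
\cG h=0\ \mbox{ in }B_3,\qquad L\cG h=h\ \mbox{ in }B_1,\\
\label{G2}
\|\cG h\|_{C^j(\R^n)}+\|\cG h\|_{H^j(\R^n)}\le
C_j'\,\|h\|_{C^{j+p_0}(B_1)}\quad\mbox{for all }j\in\N.
\end{gather}
If all the~$a_\eta$ vanish outside a fixed ball, so does~$\cG h$.
\end{lemma}

\begin{proof}
We identify functions in~$C_c^\infty(B_3)$ with their $2\pi$-periodic
extensions. For a periodic function~$g=\sum_\eta g_\eta e_\eta$
and~$\delta\in(0,1]$, set
$$ \|g\|_{j,\delta}:=\sum_{\eta\in\Z^n}(1+\delta|\eta|)^j\,|g_\eta|.$$
These norms are submultiplicative, they are equivalent for fixed~$j$,
and~$\|g\|_{j,1}\le C\|g\|_{C^{j+n+1}}$.

Fix~$\vartheta\in C_c^\infty(B_3)$ with~$\vartheta=1$ in~$B_1$.
If~$\epsilon_n$ is small, then~$\|\vartheta\rho_\eta\|_{0,1}\le1/2$ for
all~$\eta$. Since~$(1+\delta t)^j\le1+j\delta(1+t)^j$ for~$t\ge0$, for
every~$j$ there is~$\delta_j>0$ such that
$$ \|\vartheta\rho_\eta\|_{j,\delta_j}\le\frac12+
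j\,\delta_j\,\|\vartheta\rho_\eta\|_{j,1}\le\frac34\quad
\mbox{for all }\eta.$$
Consequently the operator
$$ Tg:=\sum_\eta g_\eta\,e_\eta\,\vartheta\rho_\eta,$$
which does not depend on~$j$, has norm at most~$3/4$ with respect to
each~$\|\cdot\|_{j,\delta_j}$.

By Seeley's theorem~\cite{Se}, there is a linear
extension~$h\mapsto\tilde h\in C_c^\infty(B_2)$ which is bounded in
every~$C^j$ norm. The series~$g:=\sum_{i\ge0}(-T)^i\tilde h$ converges in all
the norms above. It satisfies
$$g+Tg=\tilde h\qquad\mbox{and}\qquad
\|g\|_{j,1}\le C\|h\|_{C^{j+n+1}(B_1)},$$
with~$C$ depending on~$j$. We define
$$ \cG h:=\sum_{\eta\in\Z^n}g_\eta\,e_\eta\,a_\eta.$$
Each Schwartz seminorm of~$e_\eta a_\eta$ grows polynomially in~$\eta$, so the
series converges in~$\cS(\R^n)$. The~$C^j$ and~$H^j$ norms
of~$e_\eta a_\eta$ are~$O(\br\eta^{j+p+np/2})$, which gives~\eqref{G2}.
In~$B_1$ we have
$$ L\cG h=\sum_\eta g_\eta\,e_\eta\,(1+\rho_\eta)=g+Tg=h.$$
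The claims about the support are clear. Since~$L$ is real, we may
replace~$\cG h$ by its real part for real~$h$, and extend linearly
to complex~$h$.
\end{proof}

For the converse, we show that an operator which is not rough acts almost
locally on suitable wave packets. We fix a real, nonzero~$\psi\in
C_c^\infty(B_{1/2})$.

\begin{lemma}\label{PACKET}
Suppose that~$L$ is not rough. Then for every~$M\ge1$ there
are~$\eta\in\R^n$, with~$\lambda:=|\eta|\ge M$, and a
real~$F\in C_c^\infty(B_{1/2})$ such that~$v(x):=\psi(x)\cos(\eta\cdot x)$
satisfies
$$ \|Lv-F\|_{H^{n+1}(\R^n)}+\|Lv\|_{L^1(\R^n\setminus B_1)}
\le\lambda^{-M}.$$
\end{lemma}

\begin{proof}
Fix an integer~$N$ with~$N/2\ge n+4+M+n(M+1)/(4s)$. As~\eqref{rough} fails,
there is~$d$ such that, for every~$\delta\in(0,1)$, we
have~$E_d(m;\omega,r_0)\le(\delta r_0)^N$ for some~$\omega\in S^{n-1}$
and~$r_0\le1/2$. With~$r:=\delta r_0$, this gives~$E_d(m;\omega,r)\le r^N$,
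and~$r$ is as small as we wish.

Set~$\lambda:=r^{-2}$ and~$\eta:=\lambda\omega$. By~\eqref{scaling}, there
is~$P\in\cP_d$ such that
$$ |m-P|\le\lambda^{2-N/2}\quad\mbox{in }B_{\sqrt\lambda}(\eta).$$
In the rest of the proof, constants may depend on~$N$ and~$d$, but not
on~$\lambda$. We have~$|P|\le C\lambda^2$ in~$B_1(\eta)$, and
hence~$|P(\eta+\zeta)|\le C\lambda^2\br\zeta^d$ for all~$\zeta$. Let~$F$ be
the real part of~$P(D)(e_\eta\psi)$. Then~$Lv-F$ is the real part of the
function with Fourier transform~$(m-P)\,\hat\psi(\cdot-\eta)$. The rapid decay
of~$\hat\psi$ gives
$$ \|Lv-F\|_{H^{n+1}(\R^n)}\le C\lambda^{n+3-N/2}.$$
If~$|x|\ge T\ge2$, only the values~$t\ge T/2$ contribute to~$Lv(x)$.
So~$\|Lv\|_{L^1(\R^n\setminus B_T)}\le CT^{-2s}$, by Fubini's Theorem.
Since~$F=0$ outside~$B_1$, we conclude that
$$ \|Lv\|_{L^1(\R^n\setminus B_1)}\le
C\big(T^{n/2}\lambda^{n+3-N/2}+T^{-2s}\big).$$
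For~$T:=\lambda^{(M+1)/(2s)}$, both norms are at most~$C\lambda^{-M-1}$.
It remains to take~$\lambda$ large.
\end{proof}

We note that these wave packets satisfy, for large~$M$,
\begin{equation}\label{vsize}
\|v\|_{L^2}\ge c\qquad\mbox{and}\qquad\|v\|_{C^j}\le C_j\lambda^j,
\end{equation}
with constants independent of~$M$.

\begin{proof}[Proof of Theorem~\ref{MAIN}]
Assume~(a). Corollary~\ref{WAVE}, with a fixed small~$\epsilon$, provides
the functions needed in Lemma~\ref{SUM}. If~$\tilde f\in C_c^\infty(B_2)$ is
the Seeley extension of~$f$, then
\begin{equation}\label{ext}
u:=\tilde f+\cG(h-L\tilde f)
\end{equation}
has all the properties in~(b). Clearly (b) implies~(c), and (c)
implies~(d).

Suppose now that~(a) fails. For each integer~$M\ge1$, take~$v_M$
and~$\lambda_M$ from Lemma~\ref{PACKET}, and set
$$ I_M(f):=\int_{B_1}f\,Lv_M\,dx.$$
By coercivity and~\eqref{vsize}, $I_M(v_M)\ge c$ for large~$M$. In view of
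the second bound in~\eqref{vsize}, the functionals~$\lambda_M^{\sqrt M}I_M$
are not equicontinuous on the Fr\'echet space~$C^\infty(\overline{B_1})$.
By the uniform boundedness principle, there is a smooth~$f$ such that
$$ |I_M(f)|\ge\lambda_M^{-\sqrt M}\quad\mbox{for infinitely many }M.$$
Take a large~$M$ of this kind, and set~$\epsilon:=\lambda_M^{-\sqrt M-3}$.
Let~$u$ be bounded and $L$-harmonic in~$B_1$, with~$|u-f|\le\epsilon$ there.
Since~$\int_{\R^n}u\,Lv_M=0$, we have
$$ \lambda_M^{-\sqrt M}\le\left|\int_{B_1}(f-u)\,Lv_M-
\int_{\R^n\setminus B_1}u\,Lv_M\right|\le
C\epsilon\lambda_M^2+\lambda_M^{-M}\|u\|_{L^\infty(\R^n)}.$$
It follows that
$$\|u\|_{L^\infty(\R^n)}\ge\tfrac12\,\lambda_M^{M-\sqrt M}=
\tfrac12\,\epsilon^{-(M-\sqrt M)/(\sqrt M+3)}.$$
The last exponent is unbounded as~$M\to\infty$, so (d) fails for~$f$.
\end{proof}

\section{Random and lacunary kernels and proof of
Theorem~\ref{AE}}\label{KER}

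In this section~$J:=\ell+n+2$, as in Lemma~\ref{KS}.

\begin{proof}[Proof of Theorem~\ref{AE}(i)]
For each~$j\ge2$, choose a maximal symmetric $2^{-j}$-separated
set~$\{\pm\omega_{j,i}\}_i$ in~$S^{n-1}$. It has at most~$C2^{j(n-1)}$ points.
Let~$\psi_{j,i}$ be an even smooth function on the sphere, equal to~$1$
at~$\pm\omega_{j,i}$ and supported within distance~$2^{-j-2}$ of these two
points, with~$\|\psi_{j,i}\|_{C^J}\le C2^{jJ}$. For fixed~$j$, the supports
are disjoint. Let~$X_{j,i}$ be independent and uniformly distributed
in~$[-1,1]$, and set
$$ w:=\sum_{j\ge2}2^{-j(J+1)}\sum_iX_{j,i}\,\psi_{j,i}.$$
The series converges in~$C^J_{\rm e}$, uniformly in the coefficients. Hence
the law of~$k_w$ has compact support in~$C^\ell_{\rm e}$.

The set of~$k\in C^\ell_{\rm e}$ whose symbol satisfies~\eqref{rough}
on~$S^{n-1}$ is Borel, because the inequality in~\eqref{rough} is a closed
condition for fixed~$N$, $d$ and~$c_d$. So it suffices to show, for an
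arbitrary~$k_0\in C^\ell_{\rm e}$, that the symbol~$m$ of~$k_0+k_w$ almost
surely satisfies~\eqref{rough} with~$N:=2(J+2)$. On the sphere, $m$ is the
sum of~$w$ and a deterministic function.

Fix~$d$, and set~$N_d:=1+\dim\cP_d$ and~$r_j:=2^{-j/2}$. Since~$n\ge2$, for
large~$j$ each ball~$B_{r_j}(\omega_{j,i})$ contains~$n+1$ disjoint groups
of~$N_d$ points of the $j$th set, and no two of these points are antipodal.
For each group~$\{\xi_l\}$, choose real numbers~$t_l$ such that
$$ \max_l|t_l|=1\qquad\mbox{and}\qquad
\sum_lt_l\,P(\xi_l)=0\quad\mbox{for all }P\in\cP_d.$$
If~$E_d(m;\omega_{j,i},r_j)\le r_j^N$, then for every group
\begin{equation}\label{group}
\Big|\sum_lt_l\,m(\xi_l)\Big|\le N_d\,2^{-j(J+2)}.
\end{equation}
In each group, select a point with~$|t_l|=1$, and consider the random
coefficient of generation~$j$ attached to it. We condition on all the
coefficients except these~$n+1$. Each sum in~\eqref{group} then becomes a
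constant plus~$\pm2^{-j(J+1)}$ times its own coefficient. Hence the
probability that~\eqref{group} holds for all groups is at
most~$(N_d2^{-j})^{n+1}$.

This bound is summable over~$i$ and~$j$. By the Borel--Cantelli Lemma and the
evenness of~$m$, almost surely, for every~$d$,
$$ E_d(m;\pm\omega_{j,i},r_j)>r_j^N\quad
\mbox{for all large $j$ and all $i$.}$$
For small~$r$, any ball~$B_r(\omega)$ with~$\omega\in S^{n-1}$ contains one
of these balls with~$r/4\le r_j\le r/2$. So~$E_d(m;\omega,r)\ge(r/4)^N$ for
all~$r$ below a threshold independent of~$\omega$. Since~$E_d$ is
nondecreasing in~$r$, this gives~\eqref{rough}.
\end{proof}

We now describe the operators of part~(ii). Let~$k_0$ be smooth, even and
positive. Its symbol~$m_0$ is smooth away from the origin. Fix a
noninteger~$\beta>J$ and a large number~$\gamma$. For~$j\ge1$,
let~$i(j)\in\{1,\dots,n\}$ be congruent to~$j$ modulo~$n$, and set
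\begin{equation}\label{explicit}
m:=m_0+\delta\sum_{j\ge1}\gamma^{-j\beta}\,T_j,\qquad
T_j(\xi):=|\xi|^{2s}\cos\Big(\gamma^j\,\frac{\xi_{i(j)}}{|\xi|}\Big).
\end{equation}
On~$\{1/2\le|\xi|\le2\}$ we have~$\|T_j\|_{C^l}\le C_l\gamma^{jl}$ for
all~$l$. Thus, as for the Weierstrass function, $m$ is of class~$C^\beta$
there. By Lemma~\ref{KS}, $m$ is the symbol of a density which tends
to~$k_0$ in~$C^\ell_{\rm e}$ as~$\delta\to0$. We take~$\delta>0$ so small
that this density is positive. The densities obtained in this way are
dense among the positive elements of~$C^\ell_{\rm e}$.

\begin{proof}[Proof of Theorem~\ref{AE}(ii)]
Let~$K:=\lceil2\beta+2\rceil$. We first show that, if~$\gamma$ is large in
terms of~$n$ and~$\beta$, there is~$c>0$ such that
\begin{equation}\label{mono}
E_K(m;\omega,r)\ge c\,r^\beta\quad\mbox{for all $\omega\in S^{n-1}$
and $r\in(0,1/2]$.}
\end{equation}
Given~$\omega$, choose~$i$ with~$\omega_i^2\le1/2$. The gradient
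of~$\xi_i/|\xi|$ at~$\omega$ has length at least~$1/\sqrt2$. So there is a
vector~$y$, with~$|y|\le\sqrt2$, along which this function has
derivative~$1$ at~$\omega$. Take a large~$j$ with~$i(j)=i$,
and~$t\in[0,2\pi)$ with~$\gamma^j\omega_i+t\in2\pi\Z$. Consider the finite
difference
$$ \mathcal D F:=\sum_{l=0}^{K+1}(-1)^l\binom{K+1}l\,F(\xi^{(l)}),\qquad
\xi^{(l)}:=\omega+(t+l\pi)\gamma^{-j}y.$$
Taylor's formula gives~$T_j(\xi^{(l)})=(-1)^l+O(\gamma^{-j})$, and
so~$\mathcal DT_j=2^{K+1}+O(\gamma^{-j})$. For~$j'\ne j$ we
have~$|\mathcal DT_{j'}|\le C\min\{1,\gamma^{(j'-j)(K+1)}\}$, with~$C$
independent of~$\gamma$. Therefore, for large~$\gamma$,
$$ \sum_{j'\ne j}\gamma^{-j'\beta}\,|\mathcal DT_{j'}|\le
C\gamma^{-j\beta}\big(\gamma^{-\beta}+\gamma^{\beta-K-1}\big)
\le\gamma^{-j\beta}.$$
Also, $\mathcal Dm_0=O(\gamma^{-j(K+1)})$. Since~$\mathcal D$
annihilates~$\cP_K$, we obtain
$$ \delta\gamma^{-j\beta}\le|\mathcal Dm|\le
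2^{K+1}E_K(m;\omega,C\gamma^{-j})$$
for all~$j$ with~$i(j)=i$ beyond a threshold independent of~$\omega$. These
indices recur with period~$n$, so~\eqref{mono} follows by monotonicity
in~$r$.

The exponent in~\eqref{mono} matches the regularity of~$m$. This allows us
to use Lemma~\ref{KEY} with the same radius at all frequencies.
For~$|\eta|\ge1$, let~$P_\eta$ be the Taylor polynomial of~$m$ at~$\eta$ of
degree~$\lfloor\beta\rfloor$. With~$\omega:=\eta/|\eta|$, set
$$ \sigma_\eta(\zeta):=|\eta|^{\beta-2s}\,(m-P_\eta)(\eta+\zeta)=
|\eta|^\beta\,\sigma_\omega(\zeta/|\eta|).$$
Then~$\sigma_\eta(0)=0$ and
$$ |\sigma_\eta(\zeta)-\sigma_\eta(\zeta')|\le
C\,|\zeta-\zeta'|^s\,(|\zeta|+|\zeta'|)^{\beta-s}.$$
By scaling, it is enough to check this for~$|\eta|=1$.
If~$|\zeta|+|\zeta'|\le1/2$, it follows
from~$|\nabla\sigma_\eta(\zeta)|\le C|\zeta|^{\beta-1}$. Otherwise, it holds
separately for~$m$, by~\eqref{holder}, and for~$P_\eta$.

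Thus~\eqref{H1} holds with~$b=\beta$ and with~$H$ independent of~$\eta$.
By~\eqref{mono},
$$ E_K(\sigma_\eta;0,r)=|\eta|^\beta E_K(m;\omega,r/|\eta|)\ge
c\,r^\beta\ge r^{K/2}$$
for small~$r$. We fix a small~$r$ independent of~$\eta$, take the
function~$a$ given by Lemma~\ref{KEY} for~$\sigma_\eta$, and
set~$a_\eta:=|\eta|^{\beta-2s}a$. Since~$P_\eta(\eta+D)$ is a differential
operator and~$a=0$ in~$B_3$, we have
$$m(\eta+D)a_\eta=\sigma_\eta(D)a\quad\mbox{in }B_3.$$
For~$\eta=0$, we use Corollary~\ref{WAVE} with~$\Gamma=\varnothing$. The
functions~$a_\eta$ satisfy the assumptions of Lemma~\ref{SUM} and vanish
outside a fixed ball. Hence~\eqref{ext} gives the desired extension.
\end{proof}

\section{Recovering a potential and proofs of Theorems~\ref{INV}
and~\ref{CYL}}\label{CAL}

We write~$Q:=q_1-q_2$, and we allow constants to depend on~$A$. Since~$Q$
is bounded, the H\"older estimates need to be proved only when the
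difference of the measurements is small.

\begin{proof}[Proof of Theorem~\ref{INV}]
Assume that~$L$ is rough, and let~$\cG$ be the operator in~\eqref{ext}.
Let~$u_i$ be the solution with potential~$q_i\in\cQ_A$ and datum~$g_0$. Set
$$ z:=u_1-u_2\in\widetilde H^s(B_1),\qquad
\delta:=\|(\Lambda_{q_1}-\Lambda_{q_2})g_0\|_{H^{-s}(W)}
=\|Lz\|_{H^{-s}(W)}.$$
For every~$\xi\in\R^n$, we have~$\cG e_\xi\in\widetilde H^s(W)$.
By~\eqref{G1} and~\eqref{G2},
$$ \left|\int z\,e_\xi\right|=\left|\int z\,L\cG e_\xi\right|=
|\langle Lz,\cG e_\xi\rangle|\le C\delta\,\br\xi^{p_0+1}.$$
As~$z$ is bounded in~$H^s$, Plancherel's Theorem gives
\begin{equation}\label{s1}
\|z\|_{L^2}\le C\big(\delta\,T^{p_0+1+n/2}+T^{-s}\big)\quad
\mbox{for all }T\ge1.
\end{equation}
In~$B_1$ we have~$Qu_2=-(L+q_1)z$, and
so~$\|Qu_2\|_{H^{-2}(B_1)}\le C\|z\|_{L^2}$. Moreover, $Qu_2$ is bounded
in~$H^s(B_1)$, by~\eqref{positive} and because~$H^s\cap L^\infty$ is an
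algebra. By interpolation,
\begin{equation}\label{s2}
\|Qu_2\|_{L^2(B_1)}\le C\,\|z\|_{L^2}^{s/(2+s)}.
\end{equation}
Using the lower bound in~\eqref{positive} on~$B_{1-t}$, we also find
\begin{equation}\label{s3}
\|Q\|_{L^2(B_1)}\le C\big(t^{-s}\,\|Qu_2\|_{L^2(B_1)}+t^{1/2}\big)\quad
\mbox{for all }t\in(0,1).
\end{equation}
We combine~\eqref{s1}--\eqref{s3} and optimize in~$T$ and~$t$. This
gives~\eqref{single}.

Next, let the potentials be smooth, and set~$p:=p_0+n+3$.
For~$\varphi\in C_c^\infty(B_1)$, the function
$$\varphi-\cG\big((L+q_i)\varphi\big)$$
solves the equation with potential~$q_i$ and equals~$\varphi$ in~$B_1$. Its
exterior datum has~$H^s$ norm at most~$C\|\varphi\|_{H^p}$. We use such
solutions in~\eqref{aless}, with~$u_1=\vartheta\phi$ in~$B_1$ for an
arbitrary~$\phi\in\cS(\R^n)$, and with~$u_2=1$ on the support
of~$\vartheta$. We get
$$ \left|\int\vartheta\,Q\,\phi\right|\le
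C_{A,\vartheta}\,\|\Lambda_{q_1}-\Lambda_{q_2}\|\,\|\phi\|_{H^p},$$
which is~\eqref{lip}.

Conversely, suppose that~$L$ is not rough. Let~$q_1:=1$, and let~$u_1$ be
the corresponding solution with datum~$g_0$. For large~$M$, take~$v$, $F$
and~$\lambda$ from Lemma~\ref{PACKET}, and set
$$ \Phi:=\lambda^{-4}(F+v),\qquad z:=G_1\Phi,\qquad u_2:=u_1+z.$$
By Lemma~\ref{PACKET}, \eqref{vsize} and the inequality~$\int v\,Lv\ge0$,
$$ \|\Phi\|_{C^1}\le C\lambda^{-1}\qquad\mbox{and}\qquad
\|\Phi\|_{L^2}\ge c\lambda^{-4},$$
with constants independent of~$M$. By~\eqref{green} and~\eqref{positive},
$u_2$ is bounded in~$H^s\cap L^\infty$, and~$u_2\ge c$ in~$B_{3/4}$. We
define~$q_2:=1-\Phi/u_2$ in~$B_{1/2}$, and~$q_2:=1$ elsewhere in~$B_1$.
Then~$q_1,q_2\in\cQ_A$ for some~$A$ independent of~$M$, and
$$(L+q_2)u_2=0\ \mbox{ in }B_1,\qquad
\|q_1-q_2\|_{L^2(B_1)}\ge c\lambda^{-4}.$$
On the other hand, $z=\lambda^{-4}v+\lambda^{-4}G_1(F-Lv)$, and~$F=0$ in~$W$.
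Hence
$$ \|(\Lambda_{q_1}-\Lambda_{q_2})g_0\|_{H^{-s}(W)}=\|Lz\|_{H^{-s}(W)}
\le C\|Lv-F\|_{L^2}\le C\lambda^{-M}.$$
Letting~$M\to\infty$, we see that~\eqref{single} fails for
every~$\alpha>0$.
\end{proof}

For Theorem~\ref{CYL}, we need to know that a source with high frequency
produces a solution close to a plane wave.

\begin{lemma}\label{HF}
Let~$q\in\cQ_A$ and~$|\eta|\ge1$, and set~$\kappa:=s(1-s)/5$. Then the
function~$z_\eta:=e_\eta-m(\eta)\,G_qe_\eta$ satisfies
$$ \|z_\eta\|_{L^\infty(B_1)}\le1\qquad\mbox{and}\qquad
\|z_\eta\|_{L^1(B_1)}\le C|\eta|^{-\kappa}.$$
\end{lemma}

\begin{proof}
For~$x\in B_1$, let~$\varrho(x):=1-|x|$. The ray~$x+t\theta$ leaves~$B_1$ at
$$t(x,\theta):=-x\cdot\theta+\sqrt{(x\cdot\theta)^2+1-|x|^2}.$$
For any~$\eta\in\R^n$, set
$$ V_\eta(x):=2\int_{S^{n-1}}\int_{t(x,\theta)}^\infty
\frac{e^{it\eta\cdot\theta}}{t^{1+2s}}\,dt\,d\mu(\theta).$$
Since~$t(x,\theta)\ge\varrho$ and~$|\nabla_xt|\le C\varrho^{-1/2}$, we have,
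uniformly in~$\eta$,
\begin{equation}\label{Vb}
|V_\eta|\le V_0\le C\varrho^{-2s}\qquad\mbox{and}\qquad
|\nabla V_\eta|\le C\varrho^{-4}.
\end{equation}

For~$\delta\le1/4$, let~$\chi_\delta$ be a smooth cutoff which equals~$1$
in~$B_{1-2\delta}$ and vanishes outside~$B_{1-\delta}$,
with~$|D^j\chi_\delta|\le C\delta^{-j}$ for~$j\le2$. As~$\delta\to0$,
$$ L(\chi_\delta e_\eta)=m(\eta)e_\eta-L\big((1-\chi_\delta)e_\eta\big)
\longrightarrow\big(m(\eta)+V_\eta\big)\,e_\eta$$
pointwise in~$B_1$. The second derivatives of~$\chi_\delta e_\eta$
in~$B_{\varrho(x)/2}(x)$ are bounded by~$C_\eta\varrho(x)^{-2}$, uniformly
in~$\delta$. Hence~$|L(\chi_\delta e_\eta)|\le C_\eta\varrho^{-2s}$.

Let~$\varphi\in L^\infty(B_1)$ and~$\Phi:=G_q\varphi$. By~\eqref{green},
$\Phi\varrho^{-2s}$ is integrable. So we can test the equation for~$\Phi$
with~$\chi_\delta e_\eta$ and pass to the limit. Using also the symmetry
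of~$G_q$, we find
\begin{equation}\label{id}
\int_{B_1}z_\eta\,\varphi=\int_{B_1}e_\eta\,\big(\varphi-m(\eta)\Phi\big)=
\int_{B_1}e_\eta\,\Phi\,(q+V_\eta).
\end{equation}
This identity holds also for~$\eta=0$, in which case~$z_0=1$. Applying that
case to~$|\varphi|$, we obtain
$$ \left|\int_{B_1}z_\eta\,\varphi\right|\le
\int_{B_1}(G_q|\varphi|)\,(q+V_0)=\int_{B_1}|\varphi|.$$
This proves the first claim.

Now let~$|\varphi|\le1$. We split the last integral in~\eqref{id} by means
of~$\chi_\delta$. By~\eqref{green} and~\eqref{Vb}, the part
with~$1-\chi_\delta$ is at most~$C\delta^{1-s}$, while
$$ h:=\chi_\delta\,\Phi\,(q+V_\eta)\quad\mbox{satisfies}\quad
\|h\|_{H^s(\R^n)}\le C\delta^{-4}.$$
Translation by~$y:=\pi\eta/|\eta|^2$ changes the sign of~$e_\eta$. Hence
$$ \left|\int h\,e_\eta\right|\le\frac12\,\|h-h(\cdot+y)\|_{L^1}
\le C|\eta|^{-s}\delta^{-4}.$$
The choice~$\delta:=|\eta|^{-s/5}/4$ gives the second claim.
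\end{proof}

\begin{proof}[Proof of Theorem~\ref{CYL}]
Since~$n\ge3$, there is a unit vector~$y\in\Pi_1\cap\Pi_2$.
Any~$\xi\in\R^n$ can be written as~$\xi'+\xi''$, with~$\xi'\in\Pi_1$,
$\xi''\in\Pi_2$ and~$|\xi'|+|\xi''|\le C|\xi|$. For~$\tau\ge2$
and~$|\xi|\le c\tau$, with~$c$ small, the vectors
$$ \eta_1:=\xi'+\tau y\in\Pi_1,\qquad\eta_2:=\xi''-\tau y\in\Pi_2$$
satisfy~$\eta_1+\eta_2=\xi$ and~$\tau/2\le|\eta_i|\le2\tau$.

Let~$a_i$ be given by Corollary~\ref{WAVE} for~$\eta_i$
and~$\epsilon:=\tau^{-3}$, and set
$$g_i:=-m(\eta_i)\,e_{\eta_i}a_i\in C_c^\infty(W).$$
Then~$\|g_i\|_{H^s}\le C\tau^{p'}$ for some fixed~$p'$. By~\eqref{green}, the
solution with potential~$q_i$ and datum~$g_i$ satisfies
$$ u_i=m(\eta_i)\,G_{q_i}e_{\eta_i}+O(\tau^{-1})\quad
\mbox{uniformly in }B_1.$$
So Lemma~\ref{HF} gives~$\|u_1u_2-e_\xi\|_{L^1(B_1)}\le C\tau^{-\kappa}$.
With~$\delta:=\|\Lambda_{q_1}-\Lambda_{q_2}\|$, we deduce from~\eqref{aless}
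that
$$ \left|\int_{B_1}Q\,e_\xi\right|\le
C\big(\tau^{2p'}\delta+\tau^{-\kappa}\big)\quad\mbox{for }|\xi|\le c\tau.$$
Since~$s/2<1/2$, the extension of~$Q$ by zero is bounded
in~$H^{s/2}(\R^n)$. Splitting its Fourier transform
at~$|\xi|=c\tau^{\kappa/n}$, we get
$$ \|Q\|_{L^2(B_1)}\le C\big(\tau^{2p'+\kappa/2}\delta+\tau^{-\kappa/2}+
\tau^{-s\kappa/(2n)}\big).$$
The H\"older estimate follows by optimizing in~$\tau$.

Finally, let~$m(\xi)=|\xi_1|^{2s}+\dots+|\xi_n|^{2s}$. If~$\omega_i=0$, the
restriction of~$m$ to the line through~$\omega$ parallel to the $i$th axis
is~$m(\omega)+|t|^{2s}$. Since~$|t|^{2s}$ is homogeneous and is not a
polynomial on~$(-1,1)$, we have~$E_d(m;\omega,r)\ge c_d\,r^{2s}$. So this
operator is rough on all the coordinate hyperplanes.
\end{proof}

\end{document}
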